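\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Observation}[Theorem]{Observation}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cone}{Cone}
\newcommand{\Z}{\mathbb{Z}}
\numberwithin{equation}{section}

\title[Obstructing finite decomposition complexity]{Obstructing straight finite decomposition complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how far one can extend the theorem of Dydak and Virk that countable asymptotic dimension is equivalent to straight finite decomposition complexity (sFDC). The number of families used at a step of a decomposition may depend on all earlier scales, but any unbounded growth in the current scale, however slow, gives a strictly larger class of spaces, even among graphs of degree at most $3$. The proof rests on a homological obstruction, which also shows that an infinite, connected, locally finite graph $X$ with a coarse embedding $X\times X\to X$ does not have sFDC. Hence the first Grigorchuk group, all finitely generated branch groups, and Thompson's group $F$ have neither finite decomposition complexity nor asymptotic Property C. In particular Property A does not imply sFDC, even for finitely presented amenable groups.
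\end{abstract}

\maketitle

\section{Introduction}

This paper is about cutting a metric space into uniformly bounded pieces in finitely many steps. At step $i$ each piece is written as the union of $n_i$ families that are $R_i$-disjoint. A space has straight finite decomposition complexity (sFDC), in the sense of Dranishnikov and Zarichnyi \cite{DZ}, if this can be done with $n_i=2$ for every sequence of scales $R_i$. It has countable asymptotic dimension, in the sense of Dydak \cite{Dy}, if it can be done with some numbers $n_i$ fixed before the scales are given. Dydak and Virk \cite{DV} proved that the two properties are equivalent.

Both the finite decomposition complexity (FDC) of Guentner, Tessera and Yu \cite{GTY1} and asymptotic Property C imply sFDC, and sFDC implies Property A \cite{DZ}. Whether the last implication can be reversed was left open in \cite{DZ}. Davila \cite{Da} allowed $n_i$ to grow with $R_i$ and, extending a theorem of Ozawa \cite{Oz}, showed that subexponential growth still gives Property A for spaces of bounded geometry. To our knowledge, failure of Property A has been the only known obstruction to sFDC for such spaces, so it was not known whether this freedom enlarges the class. The standard test case is the first Grigorchuk group, for which FDC is asked about in \cite[Question 5.1.3]{GTY2} (see also \cite{Da}).

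Our main result, Theorem \ref{Main}, is the sharp form of the Dydak--Virk theorem. Let $n_i\ge 2$ be a nondecreasing function of $R_1,\ldots,R_i$. Then the resulting property is equivalent to sFDC if and only if each $n_i$ is bounded in its last variable. Sufficiency is an adaptation of the argument of \cite{DV}. Necessity requires a new obstruction to sFDC, Theorem \ref{TowerThm}, which occupies most of the paper. The same obstruction shows that finitely generated branch groups and Thompson's group $F$ do not have sFDC. This answers both questions above in the negative (Corollaries \ref{Groups} and \ref{PropA}).

Smith \cite{Sm} proved that the first Grigorchuk group has infinite asymptotic dimension by coarsely embedding every $\Z^n$ in it. That alone does not obstruct sFDC, since $\Z\wr\Z$ has FDC \cite{GTY2}. Our approach is guided by an analogy with Kropholler's hierarchy of groups, which contains neither $F$ \cite{Kr} nor the first Grigorchuk group \cite{Ga}, and by the vanishing of $H^*(F;\Z F)$ proved by Brown and Geoghegan \cite{BG}. None of these results is used in the proofs.

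\section{Preliminaries}

A \textbf{graph} is always simple, connected and locally finite, and is regarded as its set of vertices with the path metric. Products carry the $\ell^1$-metric, so the product of two graphs is a graph. We write $B(A,r)$ for the closed $r$-neighborhood of a set or a point $A$. A family of sets is \textbf{$R$-disjoint} if points of distinct members are at distance at least $R$.

A function $f\colon X\to Y$ is a \textbf{coarse embedding} if, for each $r$, both the images and the preimages of sets of diameter at most $r$ are uniformly bounded. Compositions and products of coarse embeddings are coarse embeddings, and a coarse embedding defined on a graph is Lipschitz. Countable groups carry proper left-invariant metrics (word metrics if they are finitely generated), so injective homomorphisms are coarse embeddings.

\begin{Definition}
A \textbf{decomposition} of a metric space $X$ with \textbf{scales} $R_1,\ldots,R_k$ and \textbf{widths} $n_1,\ldots,n_k$ is a sequence $\mathcal V_0,\ldots,\mathcal V_k$ of families of subsets of $X$ such that
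\begin{itemize}
\item[1.] $\mathcal V_0=\{X\}$;
\item[2.] for $1\le i\le k$, every member of $\mathcal V_{i-1}$ is the union of at most $n_i$ subfamilies of $\mathcal V_i$, each of them $R_i$-disjoint;
\item[3.] $\mathcal V_k$ is uniformly bounded.
\end{itemize}
It is \textbf{binary} if all widths equal $2$.
\end{Definition}

\begin{Definition}[\cite{DZ}, \cite{Dy}]
$X$ has \textbf{sFDC} if for all $0<R_1<R_2<\ldots$ it has, for some $k$, a binary decomposition with scales $R_1,\ldots,R_k$. It has \textbf{countable asymptotic dimension} if there are integers $n_1,n_2,\ldots$ such that for all $0<R_1<R_2<\ldots$ it has, for some $k$, a decomposition with scales $R_1,\ldots,R_k$ and widths $n_1,\ldots,n_k$.
\end{Definition}

\begin{Observation}[see \cite{DZ}]\label{Pullback}
If $f\colon X\to Y$ is a coarse embedding and $Y$ has sFDC, then $X$ has sFDC.
\end{Observation}
\begin{proof}
Given $R_1<R_2<\ldots$, choose $S_1<S_2<\ldots$ so that $d(x,y)<R_i$ implies $d(f(x),f(y))<S_i$. Take preimages of a binary decomposition of $Y$ with scales $S_i$.
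\end{proof}

As in \cite{DV}, we may replace the families of a decomposition by nested partitions.

\begin{Observation}\label{Tree}
A binary decomposition of $X\neq\emptyset$ with scales $R_1,\ldots,R_k$ yields a rooted tree, with all leaves at level $k$, and nonempty sets $X_t\subset X$ indexed by its nodes, such that:
\begin{enumerate}
\item the set of the root is $X$, and the sets of the children of a non-leaf $t$ partition $X_t$;
\item each node of level $i\ge1$ has color $1$ or $2$, and $d(X_s,X_{s'})\ge R_i$ for distinct siblings $s,s'$ of level $i$ and of the same color;
\item the sets of the leaves are uniformly bounded.
\end{enumerate}
\end{Observation}
\begin{proof}
Suppose $t$ has level $i-1$ and $X_t\subset U\in\mathcal V_{i-1}$. Write $U$ as the union of $R_i$-disjoint families $\mathcal W_1,\mathcal W_2\subset \mathcal V_i$. Assign to each $x\in X_t$ a pair $(c,W)$ with $x\in W\in\mathcal W_c$. The nonempty fibers of this assignment, colored by $c$, are the sets of the children of $t$. Each lies in a member of $\mathcal V_i$, so the construction continues.
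\end{proof}

All chain complexes have coefficients in the field $\mathbb F=\Z/2$ and vanish in negative degrees. Each comes with a homogeneous basis, whose elements are called \textbf{cells}. A cell \textbf{occurs} in a chain if its coefficient is nonzero. If $A$ is a graph or a simplicial complex, then $C(A)$ is its simplicial chain complex and $\varepsilon\colon C_0(A)\to\mathbb F$ is the sum of the coefficients. For a graph, $C(A)$ lives in degrees $0$ and $1$. The \textbf{cone} of a chain map $f\colon T\to C$ is given by
$$\Cone(f)_q=C_q\oplus T_{q-1},\qquad \partial(c,z)=(\partial c+f(z),\partial z).$$

\section{Nerves of decompositions}

In this section we fix $0<R_1<R_2<\ldots$, a binary decomposition of $X$ with scales $R_1,\ldots,R_k$, and a tree as in Observation \ref{Tree}.

\begin{Definition}
Two distinct leaves descend from two distinct children of their last common ancestor. Call the leaves \textbf{compatible} if these children have different colors. The \textbf{nerve} $N$ is the simplicial complex whose simplices are the finite sets of pairwise compatible leaves. For nonempty $U\subset X$, let $N[U]$ be the full subcomplex on the leaves $p$ with $X_p\cap U\ne\emptyset$.
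\end{Definition}

The dimension of $N$ depends on $k$, over which we have no control. The homological dimension of $N[U]$, however, is bounded in terms of $\diam U$ and the scales alone.

\begin{Lemma}\label{NerveLemma}
Let $U\subset X$ be nonempty.
\begin{enumerate}
\item $\dim N<2^k$.
\item If $\diam U<R_1$, then $N[U]$ is a simplex.
\item If $i\ge0$ and $\diam U<R_{i+1}$, then $\widetilde H_q(N[U])=0$ for all $q\ge 2^i$.
\end{enumerate}
\end{Lemma}
\begin{proof}
For a node $t$ with $X_t\cap U\ne\emptyset$, let $N_t$ be the full subcomplex of $N[U]$ on the leaves equal to or descending from $t$. If $t$ is a leaf, $N_t$ is a point. Otherwise $N_t$ is the join $M_1*M_2$, where $M_c$ is the disjoint union of the $N_s$ over the children $s$ of $t$ that have color $c$ and satisfy $X_s\cap U\neq\emptyset$. One $M_c$ may be empty, and then the join is the other one. The maximal number of vertices of a simplex thus at most doubles from a level to the preceding one. Taking $U=X$ gives (1), and also (3) for $i\ge k$.

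Let $i<k$ and $\diam U<R_{i+1}$. If $t$ has level at least $i$, then $U$ meets the set of at most one child of $t$ of each color. By induction from the leaves, $N_t$ is a simplex for all such $t$. For $i=0$ this is (2).

Suppose $h\ge1$ and $\widetilde H_q(N_s)=0$ for all $q\ge h$ and all children $s$ of $t$ under consideration. Since $h\ge1$, the same holds for $M_1$ and $M_2$. If both are nonempty, then
$$\widetilde H_q(M_1*M_2)\cong\bigoplus_{a+b=q-1}\widetilde H_a(M_1)\otimes\widetilde H_b(M_2).$$
In all cases $\widetilde H_q(N_t)=0$ for $q\ge 2h$. Starting with $h=1$ at level $i$, we reach $h=2^i$ at the root.
\end{proof}

Chain complexes with metric control are a standard tool (see, for example, \cite{KK}). We use the following version.

\begin{Definition}
A \textbf{complex over $X$} is a chain complex $E$ in which each cell $\sigma$ has a finite nonempty \textbf{support} $|\sigma|\subset X$, such that $|\tau|\subset|\sigma|$ whenever $\tau$ occurs in $\partial\sigma$. We also require $\varepsilon\partial=0$ on $E_1$, where $\varepsilon\colon E_0\to\mathbb F$ is the sum of the coefficients. For a nondecreasing function $\rho$, we call $E$ \textbf{$\rho$-bounded} if $\diam|\sigma|\le\rho(q)$ for every $q$ and every $q$-cell $\sigma$.
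\end{Definition}

For a graph $A$, the complex $C(A)$ is a complex over $A$, the support of a cell being its set of vertices.

\begin{Proposition}\label{Carrier}
Suppose $R_i>\rho(2^i)$ for all $i\ge1$. For every $\rho$-bounded complex $E$ over $X$ there is a chain map $\varphi\colon E\to C(N)$ such that $\varepsilon\varphi=\varepsilon$ and $\varphi(\sigma)\in C(N[\,|\sigma|\,])$ for every cell $\sigma$.
\end{Proposition}
\begin{proof}
This is the acyclic carrier argument. Send each $0$-cell $\sigma$ to a vertex of $N[\,|\sigma|\,]$. Suppose $\varphi$ is defined up to degree $q$, and let $\sigma$ be a $(q+1)$-cell. Then $\varphi(\partial\sigma)$ is a reduced $q$-cycle of $N[\,|\sigma|\,]$. If $q=0$, then $\diam|\sigma|\le\rho(1)<R_1$. If $2^i\le q<2^{i+1}$, then $\diam|\sigma|\le\rho(2^{i+1})<R_{i+1}$. In both cases Lemma \ref{NerveLemma} shows that $\varphi(\partial\sigma)$ is the boundary of a chain in $N[\,|\sigma|\,]$. Let $\varphi(\sigma)$ be such a chain.
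\end{proof}

\section{Tails of graphs}

To contradict Proposition \ref{Carrier} we need complexes, all bounded by one function $\rho$, that cannot be compressed into any fixed dimension. We build them by attaching cells to graphs.

\begin{Definition}
A \textbf{tail} of a graph $A$ is a pair $(T,f)$, where $T$ is a complex over $A$ with $T_0=0$, and $f\colon T\to C(A)$ is a chain map such that $|e|\subset|z|$ whenever an edge $e$ occurs in the image of a cell $z$.
\end{Definition}

Thus $f$ sends $T_1$ to $1$-cycles and vanishes on $\partial T_2$. The cone of $f$ is a complex over $A$. Its cells are the vertices and edges of $A$ and, for $q\ge1$, one $(q+1)$-cell for each $q$-cell of $T$, with the same support.

\begin{Definition}
Let $(T,f)$ be a tail of $A$ and let $\mu\colon A\to A'$ be an $L$-Lipschitz function to a graph. For each edge $xy$ of $A$ choose a geodesic from $\mu(x)$ to $\mu(y)$. This extends $\mu$ to a chain map $\mu_\#\colon C(A)\to C(A')$. The \textbf{image} of $(T,f)$ under $\mu$ is the tail $(T,\mu_\#f)$ of $A'$, in which a cell $z$ has the new support $B(\mu(|z|),L)$.
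\end{Definition}

Put $C=C(A)$. The part of $C\otimes C$ in degrees $0$ and $1$ is $C(A\times A)$, and the remaining part $C_1\otimes C_1$ is spanned by the products of two edges.

\begin{Definition}\label{Square}
The \textbf{square} of a tail $(T,f)$ of $A$ is the tail $(T^\square,f^\square)$ of $A\times A$ with
$$T^\square_1=C_1\otimes C_1,\qquad T^\square_q=(T\otimes T)_q\quad\text{for } q\ge2.$$
The differential $T^\square_2=T_1\otimes T_1\to T^\square_1$ is $f\otimes f$, and the higher differentials are those of $T\otimes T$. The map $f^\square\colon C_1\otimes C_1\to C_1(A\times A)$ is the differential of $C\otimes C$. Supports are given by $|a\otimes b|=|a|\times|b|$.
\end{Definition}

The identities required of a tail hold because $f\otimes f\colon T\otimes T\to C\otimes C$ is a chain map, and the conditions on supports hold in each factor. Comparing degrees gives
\begin{equation}\label{ConeSquare}
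\Cone(f^\square)=\Cone(f\otimes f).
\end{equation}
The point of the construction is that, since $T_0=0$, a cell of $T^\square$ of degree $q\ge2$ involves only cells of $T$ of degree \emph{less than} $q$.

\begin{Definition}
Let $(Y,g)$ be a tail of $\Gamma$, let $(T,f)$ be a tail of $A$, and let $\iota\colon\Gamma\to A$ be a function. A \textbf{map of tails over $\iota$} is a pair of chain maps $\alpha\colon C(\Gamma)\to C(A)$ and $\beta\colon Y\to T$ such that
\begin{itemize}
\item[1.] $\alpha(v)=\iota(v)$ for every vertex $v$, and $f\beta=\alpha g$;
\item[2.] for some $r$, every cell occurring in the image of a cell $\sigma$ under $\alpha$ or $\beta$ has its support in $B(\iota(|\sigma|),r)$.
\end{itemize}
\end{Definition}

Such a pair induces a chain map $\alpha\oplus\beta\colon\Cone(g)\to\Cone(f)$ that preserves $\varepsilon$ and satisfies Condition 2.

\begin{Lemma}\label{Natural}
Suppose there is a map of tails $(Y,g)\to(T,f)$ over $\iota\colon\Gamma\to A$.
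\begin{enumerate}
\item There is a map $(Y^\square,g^\square)\to(T^\square,f^\square)$ over $\iota\times\iota$.
\item If $\mu\colon A\to A'$ is $L$-Lipschitz, there is a map $(Y,g)\to(T,\mu_\#f)$ over $\mu\iota$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Use $\alpha\otimes\alpha$ on $C(\Gamma\times\Gamma)$ and on $Y^\square_1$, and $\beta\otimes\beta$ on $Y^\square_q$ for $q\ge2$. The required identities hold since $\alpha\otimes\alpha$ and $\beta\otimes\beta$ are chain maps and $(f\otimes f)(\beta\otimes\beta)=(\alpha\otimes\alpha)(g\otimes g)$. Condition 2 holds with the constant $2r$.

(2) Use the pair $(\mu_\#\alpha,\beta)$ and the constant $Lr+L$.
\end{proof}

\begin{Definition}
Let $\Gamma_m=\Z^{2^m}$, so that $\Gamma_{m+1}=\Gamma_m\times\Gamma_m$. Let $(Y^0,g_0)$ be the zero tail of $\Gamma_0=\Z$, and let $(Y^{m+1},g_{m+1})$ be the square of $(Y^m,g_m)$. The \textbf{model complex} $K^m$ is $\Cone(g_m)$.
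\end{Definition}

For example, $K^0$ and $K^1$ are the cellular chain complexes of the line and of the plane. By induction, the group $\Z^{2^m}$ acts on $K^m$ by chain maps, permuting the cells with finitely many orbits and translating their supports. Consequently the supports are uniformly bounded, and a bounded subset of $\Gamma_m$ meets the supports of only finitely many cells.

Call a cochain \textbf{finite} if it is nonzero on only finitely many cells. By the last remark, the finite cochains on each of $K^m$, $Y^m$ and $C(\Gamma_m)$ form a cochain complex, and the dual of $g_m$ preserves finiteness. We write $H^*_c$ for the cohomology of finite cochains.

\begin{Lemma}\label{Depth}
$H^q_c(K^m)=0$ for all $q\le m$.
\end{Lemma}
\begin{proof}
Since $\Gamma_m$ is infinite and connected, $H^0_c(C(\Gamma_m))=0$. In particular the lemma holds for $m=0$. By the long exact sequence of a cone, the assertion for $m$ is equivalent to the following one: the map
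$$g_m^{(q)}\colon H^q_c(C(\Gamma_m))\to H^q_c(Y^m)$$
induced by $g_m$ is injective for $q\le m$ and surjective for $q\le m-1$.

Assume this. The finite cochains on a tensor product form the tensor product of the complexes of finite cochains. By the K\"unneth formula, $g_m\otimes g_m$ induces in degree $q$ the map
$$\bigoplus_{a+b=q,\ a,b\ge1} g_m^{(a)}\otimes g_m^{(b)}.$$
Terms with $a=0$ or $b=0$ are absent because $H^0_c$ vanishes for both $C(\Gamma_m)$ and $Y^m$. In every remaining term $a,b\le q-1$. Hence this map is injective for $q\le m+1$ and surjective for $q\le m$. By \eqref{ConeSquare} we have $K^{m+1}=\Cone(g_m\otimes g_m)$, so the long exact sequence gives $H^q_c(K^{m+1})=0$ for $q\le m+1$.
\end{proof}

\begin{Definition}
Let $N$ be a simplicial complex with a point $x_p\in\Gamma_m$ assigned to each vertex $p$. A linear map $\psi\colon K^m\to C(N)$ is \textbf{local} if there is $r$ such that $|\sigma|\subset B(x_p,r)$ whenever a simplex containing $p$ occurs in $\psi(\sigma)$.
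\end{Definition}

Sums of local maps are local. If $\psi$ is local, so is $\partial\psi$. So is $\psi\partial$, because the supports in $K^m$ are nonempty and uniformly bounded.

\begin{Proposition}\label{NoCompression}
If $\dim N\le m$, then $\varepsilon\psi=0$ for every local chain map $\psi\colon K^m\to C(N)$.
\end{Proposition}
\begin{proof}
Suppose $0\le q\le m$ and $\psi$ vanishes in all degrees above $q$, as it does for $q=m$. We will find a local chain map $\psi'$ that vanishes in all degrees above $q-1$ and satisfies $\varepsilon\psi'=\varepsilon\psi$. After $m+1$ such steps we reach the zero map, which proves the proposition.

Let $r$ witness that $\psi$ is local. For a cochain $u$, let $|u|$ be the union of the supports of the cells on which $u$ is nonzero. For a $q$-simplex $\tau$ of $N$ and a $q$-cell $\sigma$, let $u_\tau(\sigma)$ be the coefficient of $\tau$ in $\psi(\sigma)$. Then $|u_\tau|\subset B(x_p,r)$ for each $p\in\tau$, so $u_\tau$ is a finite cochain. It is a cocycle, because $\psi\partial=\partial\psi=0$ on $K^m_{q+1}$.

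As $\mathbb F$ is finite, there are, up to translation, only finitely many $q$-cocycles $u$ with $|u|$ inside a ball of radius $r$. By Lemma \ref{Depth} each is the coboundary of a finite cochain. Hence there are a constant $s$ and finite $(q-1)$-cochains $h_\tau$ such that
$$u_\tau=h_\tau\circ\partial\qquad\text{and}\qquad |h_\tau|\subset B(|u_\tau|,s)$$
for all $\tau$, with $h_\tau=0$ when $u_\tau=0$. If $q=0$, this says that all $u_\tau$ vanish, and we take $\psi'=\psi=0$.

If $q\geq 1$, define $h(\sigma)=\sum_\tau h_\tau(\sigma)\,\tau$ on $(q-1)$-cells, and $h=0$ in all other degrees. The sum is finite. Indeed, if $h_\tau(\sigma)\neq0$, then $\tau$ occurs in $\psi(\sigma')$ for one of the finitely many cells $\sigma'$ whose support meets $B(|\sigma|,s)$. The map $h$ is local, with constant $r+s$, and $h\partial=\psi$ on $K^m_q$. Therefore $\psi'=\psi+h\partial+\partial h$ is a local chain map that vanishes in degrees $q$ and above. Finally $\varepsilon\psi'=\varepsilon\psi$, since $\varepsilon\partial=0$ and $\partial$ vanishes on $K^m_0$.
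\end{proof}

\section{Towers of squares}

\begin{Definition}
Let $\mathbf L=(L_1,L_2,\ldots)$ be a sequence of numbers $L_j\ge1$. An \textbf{$\mathbf L$-tower} of \textbf{height} $m$ over a graph $X$ consists of infinite graphs $A_0=X,A_1,\ldots,A_m$ and $L_j$-Lipschitz coarse embeddings
$$\mu_j\colon A_j\times A_j\to A_{j-1},\qquad 1\le j\le m.$$
\end{Definition}

\begin{Theorem}\label{TowerThm}
If, for some sequence $\mathbf L$, there are $\mathbf L$-towers of every height over a graph $X$, then $X$ does not have sFDC.
\end{Theorem}
\begin{proof}
\textbf{Step 1:} Choosing the scales. Define numbers $b_j(q)$, for $j\ge0$ and $q\ge1$, by recursion on $q$:
$$b_j(1)=4L_{j+1},\qquad b_j(q)=2L_{j+1}\bigl(b_{j+1}(q-1)+1\bigr)\quad\text{for }q\ge2.$$
By induction on $q$ we have $b_j(q)\le b_j(q+1)$ for all $j$. Put $\rho(0)=\rho(1)=1$ and $\rho(q)=b_0(q-1)$ for $q\ge2$. Choose $R_1<R_2<\ldots$ with $R_i>\rho(2^i)$. These choices depend only on $\mathbf L$.

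Suppose $X$ has a binary decomposition with scales $R_1,\ldots,R_k$. Let $N$ be its nerve and put $m=2^k$, so that $\dim N<m$. Take an $\mathbf L$-tower of height $m+1$ over $X$.

\textbf{Step 2:} Building a $\rho$-bounded complex. Let $(T^m,f_m)$ be the zero tail of $A_m$. For $j=m-1,\ldots,0$, let the tail $(T^j,f_j)$ of $A_j$ be the image under $\mu_{j+1}$ of the square of $(T^{j+1},f_{j+1})$.

We claim that the supports of the $q$-cells of $T^j$ have diameter at most $b_j(q)$. This is vacuous for $j=m$. Assume it for $j+1$. In the square of $T^{j+1}$, the support of a $1$-cell has diameter $2$. For $q\ge2$, a $q$-cell is a product of two cells of degree at most $q-1$, so its support has diameter at most $2b_{j+1}(q-1)$. Taking the image under $\mu_{j+1}$ turns a support of diameter $D$ into one of diameter at most $L_{j+1}(D+2)$. The claim follows. Thus $E=\Cone(f_0)$ is a $\rho$-bounded complex over $X$.

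\textbf{Step 3:} Mapping the model complex to $E$. The graph $A_{m+1}$ is infinite and locally finite, so it contains a geodesic ray $\gamma$. The function
$$n\mapsto\bigl(\gamma(\max(n,0)),\gamma(\max(-n,0))\bigr)$$
embeds $\Z$ isometrically in $A_{m+1}\times A_{m+1}$. Composing it with $\mu_{m+1}$ gives a coarse embedding $\iota_m\colon\Gamma_0\to A_m$. Define coarse embeddings
$$\iota_j=\mu_{j+1}\circ(\iota_{j+1}\times\iota_{j+1})\colon\Gamma_{m-j}\to A_j,\qquad j=m-1,\ldots,0.$$
The pair $((\iota_m)_\#,0)$ is a map between zero tails over $\iota_m$. By Lemma \ref{Natural} and induction, there is a map $(Y^{m-j},g_{m-j})\to(T^j,f_j)$ over $\iota_j$ for each $j$. For $j=0$ we obtain a chain map $\theta\colon K^m\to E$ with $\varepsilon\theta=\varepsilon$, and a number $r$ such that every cell occurring in $\theta(\sigma)$ has its support in $B(\iota_0(|\sigma|),r)$.

\textbf{Step 4:} The contradiction. Let $\varphi\colon E\to C(N)$ be given by Proposition \ref{Carrier}, and put $\psi=\varphi\theta$. The sets $X_p$ of the leaves are uniformly bounded and $\iota_0$ is a coarse embedding, so the sets $D_p=\iota_0^{-1}(B(X_p,r))$ are uniformly bounded. Choose $x_p\in D_p$, or any $x_p\in\Gamma_m$ if $D_p$ is empty.

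If a simplex containing $p$ occurs in $\psi(\sigma)$, then $X_p$ meets the support of a cell occurring in $\theta(\sigma)$, and so $|\sigma|$ meets $D_p$. As the supports in $K^m$ are uniformly bounded, $\psi$ is local. But $\varepsilon\psi=\varepsilon\ne0$, contradicting Proposition \ref{NoCompression}.
\end{proof}

\begin{Corollary}\label{SelfSquare}
If $X$ is an infinite graph and $X\times X$ coarsely embeds in $X$, then $X$ does not have sFDC.
\end{Corollary}
\begin{proof}
Take $A_j=X$ and the same embedding at every level.
\end{proof}

\begin{Remark}
If the embedding is $L$-Lipschitz, $L\ge1$, then $b_j(q)\le(4L)^q$. So $X$ has no binary decomposition with the explicit scales $R_i=(4L)^{2^i}$.
\end{Remark}

\begin{Corollary}\label{Chain}
Let $H_0,H_1,\ldots$ be infinite finitely generated groups such that $H_j\times H_j$ is isomorphic to a subgroup of $H_{j-1}$ for all $j\ge1$. Then no countable group containing $H_0$ has sFDC.
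\end{Corollary}
\begin{proof}
Apply Theorem \ref{TowerThm} to the Cayley graphs of the $H_j$, and then Observation \ref{Pullback}.
\end{proof}

Let $G$ act faithfully on a locally finite rooted tree in which each vertex has at least two children, and suppose the action is transitive on each level. Let $\operatorname{rist}(v)$ be the subgroup acting trivially outside the subtree at $v$. If, for every $j$, the direct product of the groups $\operatorname{rist}(v)$ over level $j$ has finite index in $G$, then $G$ is called a \textbf{branch group}. The first Grigorchuk group is a finitely generated branch group (see \cite{BGS}).

\begin{Corollary}\label{Groups}
Suppose a countable group contains Thompson's group $F$ or a finitely generated branch group, for instance the first Grigorchuk group. Then it has none of the following properties: sFDC, countable asymptotic dimension, FDC, weak FDC, asymptotic Property C.
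\end{Corollary}
\begin{proof}
Each of the listed properties implies sFDC. See \cite{DV} for countable asymptotic dimension, \cite{DZ} for FDC and asymptotic Property C, and \cite[Proposition 4.7]{RR} for weak FDC. So it suffices to check the hypothesis of Corollary \ref{Chain}.

The group $F$ of dyadic piecewise linear homeomorphisms of $[0,1]$ is infinite and finitely generated, and the stabilizer of $1/2$ is isomorphic to $F\times F$ (see \cite{CFP}). Take $H_j=F$.

For a finitely generated branch group $G$, take $H_j=\operatorname{rist}(v)$ with $v$ of level $j$. The groups $\operatorname{rist}(v)$ of one level are conjugate, so a finite direct power of $H_j$ has finite index in $G$. Since $G$ is infinite and finitely generated, so is $H_j$. If $w,w'$ are distinct children of $v$, then $\operatorname{rist}(w)\times\operatorname{rist}(w')\le\operatorname{rist}(v)$.
\end{proof}

\begin{Corollary}\label{PropA}
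There is a finitely presented amenable group without sFDC. In particular, Property A implies none of the properties in Corollary \ref{Groups}, even for finitely presented groups.
\end{Corollary}
\begin{proof}
The first Grigorchuk group embeds in a finitely presented amenable group \cite{Gr}, and finitely generated amenable groups have Property A \cite{Yu}.
\end{proof}

Our method says nothing about Property A for $F$, and it does not distinguish FDC from sFDC. It also leaves the following unanswered.

\begin{Question}
Is there a finitely generated group of intermediate growth that has sFDC?
\end{Question}

\section{Countable asymptotic dimension}

We first use Theorem \ref{TowerThm} to show that no unbounded estimate on dimension growth implies sFDC.

An \textbf{$R$-chain} is a finite sequence of points in which consecutive terms are at distance at most $R$. An \textbf{$(n,R)$-coloring} with \textbf{bound} $S$ is a coloring of a space by at most $n$ colors in which every monochromatic $R$-chain has diameter at most $S$. Splitting each color into its $R$-chain components expresses the space as the union of at most $n$ uniformly bounded $R$-disjoint families. The line and the ray have $(2,R)$-colorings for all $R$, by long intervals of alternating colors.

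\begin{Lemma}\label{Stretch}
Let $A$ be an infinite graph of degree at most $3$ and let $\ell\ge4$ be an integer. There is an infinite graph $Q_\ell(A)$ of degree at most $3$, with a vertex of degree $2$, such that:
\begin{enumerate}
\item there is an $11\ell$-Lipschitz coarse embedding $A\times A\to Q_\ell(A)$;
\item if $R\le\ell/4$, then $Q_\ell(A)$ has a $(2,R)$-coloring with bound $\ell$;
\item for any $R$, if $A$ has an $(n,R)$-coloring with bound $S$, then $Q_\ell(A)$ has an $(n^2,R)$-coloring with bound $12\ell(2S+1)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Replace each vertex $v$ of $A\times A$ by a path $P_v$ with $\deg v\le6$ vertices, and attach the edges at $v$ to distinct vertices of $P_v$. Call the vertices of the resulting graph principal. Subdivide each of its edges into $\ell$ edges to obtain $Q=Q_\ell(A)$.

Let $\mu\colon A\times A\to Q$ send $v$ to a vertex of $P_v$. Let $\pi\colon Q\to A\times A$ collapse the subdivided $P_v$ to $v$, and send the two halves of a subdivided edge $vw$ to $v$ and $w$ (a midpoint goes to either). Then $\pi$ is $1$-Lipschitz, $\mu$ is $11\ell$-Lipschitz, and $\pi\mu$ is the identity. This proves (1).

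For (2), give one color to the points within $\ell/4$ of a principal vertex, and the other color to the rest. The balls of radius $\ell/4$ about distinct principal vertices are at least $\ell/2$ apart. So are points of the second color on distinct subdivided edges. A monochromatic $R$-chain therefore stays in one such ball or in one subdivided edge.

For (3), color $A\times A$ by pairs of colors and pull this coloring back by $\pi$. A monochromatic $R$-chain in $Q$ projects to monochromatic $R$-chains in both factors, so its image under $\pi$ has diameter at most $2S$. Since $d(x,\mu\pi(x))\le6\ell$ for all $x\in Q$, we have $d(x,y)\le12\ell\,(d(\pi(x),\pi(y))+1)$, which gives the bound.
\end{proof}

\begin{Theorem}\label{Slow}
Let $w\colon(0,\infty)\to\{2,3,\ldots\}$ be nondecreasing and unbounded. There is a graph $X$ of degree at most $3$ that does not have sFDC although, for every $R>0$, it is the union of at most $w(R)$ uniformly bounded $R$-disjoint families.
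\end{Theorem}
\begin{proof}
Put $c_j=2^{2^j}$, and choose integers $4\le\ell_1<\ell_2<\ldots$ with $w(\ell_j/4)\ge c_j$. For each $m\ge1$ define
$$A^m_m=\Z,\qquad A^m_{j-1}=Q_{\ell_j}(A^m_j)\quad\text{for }j=m,\ldots,1.$$
Form $X$ from the ray $\{0,1,2,\ldots\}$ and the graphs $A^m_0$ by joining, for each $m$, the vertex $2^m$ of the ray by an edge to a vertex of degree $2$ in $A^m_0$. Then $X$ has degree at most $3$. Call the ray and the graphs $A^m_0$ the parts of $X$. Each part is isometrically embedded.

By Lemma \ref{Stretch}(1), the graphs $X,A^m_1,\ldots,A^m_m$ form a tower of height $m$ with $L_j=11\ell_j$. By Theorem \ref{TowerThm}, $X$ does not have sFDC.

Fix $R>0$ and let $j\ge0$ be the least integer with $R\le\ell_{j+1}/4$. Then $w(R)\ge c_j$. If $m>j$, then $A^m_j$ has a $(2,R)$-coloring with bound $\ell_{j+1}$, by Lemma \ref{Stretch}(2). Applying Lemma \ref{Stretch}(3) $j$ times gives a $(c_j,R)$-coloring of $A^m_0$ with a bound independent of $m$. For each of the finitely many $m\le j$, start instead with a $(2,R)$-coloring of $A^m_m=\Z$ and obtain a $(c_m,R)$-coloring of $A^m_0$. Hence all parts have $(c_j,R)$-colorings, using one set of colors, with a common bound $S$.

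Consider a monochromatic $R$-chain in $X$. Whenever two consecutive terms lie in different parts, a geodesic between them passes through a vertex $2^m$ of the ray. Mark one such vertex; it is within $R$ of both terms. Between two successive changes of part the chain moves by at most $S$. So the marked vertices form an $(S+2R)$-chain in $\{2^m\mid m\ge1\}$. The gaps of this set tend to infinity, so all such chains have diameter at most some $S'$. The original chain then has diameter at most $S'+2(S+R)$. Thus $X$ has a $(c_j,R)$-coloring.
\end{proof}

\begin{Remark}
A space of bounded geometry with subexponential asymptotic dimension growth has Property A \cite{Oz}. So for slowly growing $w$, Theorem \ref{Slow} gives further spaces with Property A and without sFDC.
\end{Remark}

\begin{Definition}
A \textbf{width rule} $\nu$ is a sequence of functions $\nu_i\colon(0,\infty)^i\to\{2,3,\ldots\}$, $i\ge1$, each nondecreasing in every variable. A metric space is \textbf{$\nu$-decomposable} if for all $0<R_1<R_2<\ldots$ it has, for some $k$, a decomposition with scales $R_1,\ldots,R_k$ and widths $\nu_i(R_1,\ldots,R_i)$, $1\le i\le k$.
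\end{Definition}

A space has countable asymptotic dimension exactly when it is $\nu$-decomposable for a rule consisting of constant functions. The theorem of Dydak and Virk is therefore the case of constant $\nu_i$ in the implication (1)$\Rightarrow$(2) below.

\begin{Theorem}\label{Main}
For a width rule $\nu$ the following are equivalent:
\begin{enumerate}
\item for all $i\ge1$ and all $R_1,\ldots,R_{i-1}$, the function $t\mapsto\nu_i(R_1,\ldots,R_{i-1},t)$ is bounded;
\item a metric space is $\nu$-decomposable if and only if it has sFDC;
\item every $\nu$-decomposable graph of degree at most $3$ has sFDC.
\end{enumerate}
\end{Theorem}
\begin{proof}
(1)$\Rightarrow$(2). Spaces with sFDC are $\nu$-decomposable because $\nu_i\ge2$. Conversely, let $X$ be $\nu$-decomposable and let $R_1<R_2<\ldots$ be given. Put $m_0=0$ and define recursively
$$n_i=\max_{t>0}\nu_i(S_1,\ldots,S_{i-1},t),\qquad m_i=m_{i-1}+n_i,\qquad S_i=R_{m_i}.$$
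The sequence $S_i$ is increasing, so $X$ has a decomposition $\mathcal V_0,\ldots,\mathcal V_k$ with scales $S_i$ and widths $n_i$.

Following \cite{DV}, we split off one family at a time. Write each $U\in\mathcal V_{i-1}$ as the union of $S_i$-disjoint families $\mathcal W^U_1,\ldots,\mathcal W^U_{n_i}\subset\mathcal V_i$, some possibly empty. For $0\le p\le n_i$, let $U_p$ be the union of all members of the families $\mathcal W^U_c$ with $c>p$, so that $U_0=U$ and $U_{n_i}=\emptyset$. Put $\mathcal U_{m_i}=\mathcal V_i$ for $0\le i\le k$, and
$$\mathcal U_{m_{i-1}+p}=\mathcal V_i\cup\{U_p\mid U\in\mathcal V_{i-1}\}\qquad\text{for }0<p<n_i.$$
The set $U_{p-1}$ is the union of the two $S_i$-disjoint families $\mathcal W^U_p$ and $\{U_p\}$, the latter being omitted when $p=n_i$. Members of $\mathcal V_i$ pass unchanged to the next stage. Since $R_j\le S_i$ for $j\le m_i$, the families $\mathcal U_0,\ldots,\mathcal U_{m_k}$ form a binary decomposition with scales $R_1,\ldots,R_{m_k}$.

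(2)$\Rightarrow$(3) is immediate.

(3)$\Rightarrow$(1). Suppose (1) fails for the index $i$. By monotonicity there is $a>0$ such that $t\mapsto\nu_i(a,\ldots,a,t)$ is unbounded. Define $w(t)=2$ for $t\le a$ and $w(t)=\nu_i(a,\ldots,a,t)$ for $t>a$. Let $X$ be the graph given by Theorem \ref{Slow}. It does not have sFDC, and we claim it is $\nu$-decomposable.

Let $R_1<R_2<\ldots$ be given. If $R_1\le a$, then a single step of width $w(R_1)=2$ decomposes $X$. If $R_1>a$, then $w(R_i)\le\nu_i(R_1,\ldots,R_i)$. In that case take $\mathcal V_0=\ldots=\mathcal V_{i-1}=\{X\}$, and let $\mathcal V_i$ be a cover of $X$ formed by at most $w(R_i)$ uniformly bounded $R_i$-disjoint families. Thus (3) fails.
\end{proof}

Davila \cite{Da} calls a nondecreasing function $s$ a decomposition complexity growth function for $X$ if, for every nondecreasing sequence of scales $R_i$, the space $X$ has a decomposition with widths $s(R_i)$.

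\begin{Corollary}
Let $s\colon(0,\infty)\to\{2,3,\ldots\}$ be nondecreasing. Having $s$ as a decomposition complexity growth function implies sFDC if and only if $s$ is bounded.
\end{Corollary}
\begin{proof}
If $s$ is bounded, apply Theorem \ref{Main} with $\nu_i(R_1,\ldots,R_i)=s(R_i)$. If it is unbounded, apply Theorem \ref{Slow} with $w=s$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGS} L.~Bartholdi, R.~Grigorchuk, Z.~\v Suni\'c, \emph{Branch groups}, Handbook of Algebra, Vol.~3, North-Holland, 2003, 989--1112.

\bibitem{BG} K.~S.~Brown, R.~Geoghegan, \emph{An infinite-dimensional torsion-free $FP_\infty$ group}, Invent. Math. 77 (1984), 367--381.

\bibitem{CFP} J.~W.~Cannon, W.~J.~Floyd, W.~R.~Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. 42 (1996), 215--256.

\bibitem{Da} T.~Davila, \emph{Decomposition complexity growth of finitely generated groups}, arXiv:1902.08561.

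\bibitem{DZ} A.~Dranishnikov, M.~Zarichnyi, \emph{Asymptotic dimension, decomposition complexity, and Haver's property C}, Topology Appl. 169 (2014), 99--107.

\bibitem{Dy} J.~Dydak, \emph{Coarse amenability and discreteness}, arXiv:1307.3943.

\bibitem{DV} J.~Dydak, \v Z.~Virk, \emph{Preserving coarse properties}, arXiv:1506.08287.

\bibitem{Ga} G.~Gandini, \emph{Cohomological invariants and the classifying space for proper actions}, Groups Geom. Dyn. 6 (2012), 659--675.

\bibitem{Gr} R.~I.~Grigorchuk, \emph{An example of a finitely presented amenable group not belonging to the class $EG$}, Sb. Math. 189 (1998), 75--95.

\bibitem{GTY1} E.~Guentner, R.~Tessera, G.~Yu, \emph{A notion of geometric complexity and its application to topological rigidity}, Invent. Math. 189 (2012), 315--357.

\bibitem{GTY2} E.~Guentner, R.~Tessera, G.~Yu, \emph{Discrete groups with finite decomposition complexity}, Groups Geom. Dyn. 7 (2013), 377--402.

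\bibitem{KK} M.~Kapovich, B.~Kleiner, \emph{Coarse Alexander duality and duality groups}, J. Differential Geom. 69 (2005), 279--352.

\bibitem{Kr} P.~H.~Kropholler, \emph{On groups of type $(FP)_\infty$}, J. Pure Appl. Algebra 90 (1993), 55--67.

\bibitem{Oz} N.~Ozawa, \emph{Metric spaces with subexponential asymptotic dimension growth}, Internat. J. Algebra Comput. 22 (2012), no.~2.

\bibitem{RR} D.~A.~Ramras, B.~W.~Ramsey, \emph{Extending properties to relatively hyperbolic groups}, arXiv:1410.0060.

\bibitem{Sm} J.~Smith, \emph{The asymptotic dimension of the first Grigorchuk group is infinity}, Rev. Mat. Complut. 20 (2007), 119--121.

\bibitem{Yu} G.~Yu, \emph{The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space}, Invent. Math. 139 (2000), 201--240.

\end{thebibliography}

\end{document}
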